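\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\ff}{\mathbf f}
\newcommand{\FF}{\mathbf F}

\begin{document}

\title{\bf Fredholm determinants for the eigenvalues of\\ non-null real sample covariance matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We express the distribution of the largest eigenvalue of a real Gaussian sample covariance matrix through two Fredholm determinants with explicit contour integral kernels. The formula is exact for every population covariance, every number of variables and every number $M\ge2$ of samples. The same kernels give the distribution of the $j$th largest eigenvalue for each $j$. From this we obtain closed formulas for the real counterparts of the Baik--Ben Arous--P\'ech\'e distributions, with any number of critical population eigenvalues, and convergence to them at the rate $M^{-1/3}$. The method also gives the exact non-null distribution of Roy's largest root for two samples, and that of each eigenvalue of a GOE matrix with an arbitrary external source.
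\end{abstract}

\section{Introduction}

Let $\vec y_1,\dots,\vec y_M$ be independent centered \emph{real} Gaussian vectors in $\R^N$ with positive definite covariance $\Sigma$, and let
\[
S=\frac1M\sum_{i=1}^M\vec y_i\vec y_i^{\,T}.
\]
We write $\ell_1,\dots,\ell_N$ for the eigenvalues of $\Sigma$, $\pi_j=\ell_j^{-1}$, and $\lambda_1\ge\lambda_2\ge\cdots$ for the eigenvalues of $S$, with $\lambda_j=0$ for $j>N$. (Subtracting the sample mean only removes one sample.)

For \emph{complex} samples, the distribution function of $\lambda_1$ is a Fredholm determinant with a double contour integral kernel, whatever $\Sigma$ is. Baik, Ben Arous and P\'ech\'e \cite{BBP} used this fact to discover the phase transition of $\lambda_1$ and to compute the distributions $F_k(x;w_1,\dots,w_k)$ which govern it. The determinant comes from the Harish-Chandra--Itzykson--Zuber integral over the unitary group. No such evaluation is known for the orthogonal group. For this reason real samples, which are the ones that occur in statistics, were left in \cite{BBP} as the main open problem.

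The location and the scale of the real transition have since been established by other methods. The question of an exact solution has remained. Is there a real analogue of the determinant, and what are the real analogues of the functions $F_k$? This paper answers both questions.

\subsection{Some known results for real sample covariance matrices}

\begin{itemize}
\item \textbf{Null case.} When $\Sigma=I$ the eigenvalues form a Pfaffian point process, and $\lambda_1$ has the GOE Tracy--Widom limit \cite{Johnstone}. The limit of $\lambda_j$ was computed in \cite{Dieng}.

\item \textbf{General $\Sigma$, finite size.} The classical expression for $\PP(\lambda_1\le\xi)$ is a hypergeometric function of a matrix argument, that is, a series of zonal polynomials \cite{Constantine,Muirhead}. It can be evaluated from a system of differential equations of rank $2^N$ \cite{HNTT}. The mean density of eigenvalues was found in \cite{RKG}. The work closest to ours is that of Wirtz, Kieburg and Guhr \cite{WKG1,WKG2}. By a Fourier transform they mapped $\PP(\lambda_1\le\xi)$ to an orthogonally invariant integral over $M\times M$ matrices, which leads to a Pfaffian, and they gave a compact formula when every population eigenvalue is double. Integrals of this type also appear in \cite{Kaneko}.

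\item \textbf{Phase transition.} Suppose that all but finitely many $\ell_j$ equal $1$ and that $M/N=\gamma^2$. The critical value is $1+\gamma^{-1}$, as for complex samples \cite{BS,Paul}. Bloemendal and Vir\'ag \cite{BV1,BV2} proved convergence in the critical window for any number of distinguished eigenvalues. They described the limit by a random Schr\"odinger operator, a diffusion and a boundary value problem; see \cite{BWZ} for eigenvectors. Mo \cite{Mo} found a formula for the limit when there is one distinguished eigenvalue. To our knowledge no formula was known for two or more.
\end{itemize}

\subsection{Definition of the kernels}

All our results use one construction. Its data are a function $H$, an analytic square root $h$ of $H$, a path $\Gamma$ running from infinity in the lower half plane to infinity in the upper half plane, a contour $\cC$ to the left of $\Gamma$, and a base point $o$ on the left of the real axis. Set
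\begin{equation}\label{eq:V}
V(t,v)=\frac1{t-v}\Bigl(\frac{H'(t)}{H(t)}-\frac{H'(v)}{H(v)}\Bigr).
\end{equation}
This function is regular at $t=v$.

\begin{definition}\label{def:L}
For $y,z\in\Gamma$ and $a\in\{o,\infty\}$, let
\begin{equation}\label{eq:L}
L_a(y,z)=\frac{h(z)}{2\pi i}\int_{\cC}\biggl(\frac{h(y)}{y-v}-\frac12\int_a^y h(t)V(t,v)\,dt\biggr)\frac{dv}{(z-v)H(v)}.
\end{equation}
Here $\infty$ is the upper end of $\Gamma$, and the path from $o$ follows the real axis until it meets $\Gamma$. For $\tau\in\mathbb C$, let
\begin{equation}\label{eq:D}
D_1(\tau)=\det\bigl(1+(\tau-1)(L_o+\tau L_\infty)\bigr),\qquad
D_2(\tau)=\det\bigl(1+(\tau^2-1)L_\infty\bigr),
\end{equation}
where
\begin{equation}\label{eq:series}
\det(1+L)=\sum_{n\ge0}\frac1{n!}\int_{\Gamma^n}\det\bigl(L(z_i,z_j)\bigr)_{i,j=1}^n\prod_{i=1}^n\frac{dz_i}{2\pi i}.
\end{equation}
\end{definition}

We denote by $B(y,z)$ the kernel \eqref{eq:L} with the integral over $t$ omitted.

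For the matrix $S$ and a threshold $\xi>0$, the data are
\begin{equation}\label{eq:H}
H(z)=z^{M-1}e^{-M\xi z}\prod_{j=1}^N\frac1{1-\ell_jz},\qquad
V(t,v)=-\frac{M-1}{tv}+\sum_{j=1}^N\frac1{(\pi_j-t)(\pi_j-v)},\qquad o=0.
\end{equation}
The root $h$ is analytic in $\{\Re z>0\}\setminus[\min_j\pi_j,\infty)$ and positive on $(0,\min_j\pi_j)$. The path $\Gamma$ is a polygonal path in this domain, from $\infty e^{-i\phi}$ to $\infty e^{i\phi}$ with $0<\phi<\pi/2$. The contour $\cC$ is a small counterclockwise circle around $0$. By Cauchy's theorem, $D_1$ and $D_2$ do not depend on these choices.

\subsection{Main results}

\begin{theo}\label{thm:main}
Let $M\ge2$ and $N\ge1$, and let $\Sigma$ be any positive definite matrix. For $\xi>0$ let $\cN=\#\{j:\lambda_j>\xi\}$. With the data \eqref{eq:H}, for all $\tau\in\mathbb C$,
\begin{equation}\label{eq:main}
D_1(\tau)=\E\bigl[\tau^{\cN}\bigr]\,\E\bigl[\tau^{2\lfloor\cN/2\rfloor}\bigr],\qquad
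D_2(\tau)=\Bigl(\E\bigl[\tau^{2\lfloor\cN/2\rfloor}\bigr]\Bigr)^2.
\end{equation}
In particular,
\begin{equation}\label{eq:top}
\PP(\lambda_1\le\xi)=\frac{\det(1-L_0)}{\sqrt{\det(1-L_\infty)}},\qquad
\PP(\lambda_2\le\xi)=\sqrt{\det(1-L_\infty)},
\end{equation}
and $\PP(\lambda_j\le\xi)$ is the sum of the first $j$ Taylor coefficients of $D_1(\tau)/\sqrt{D_2(\tau)}$ at $\tau=0$.
\end{theo}

\begin{remark}
The kernel $B$ is the complex kernel of \cite{BBP} for $M-1$ samples, written in the contour variables (see Section \ref{sec:finiterank}). The passage from complex to real samples thus consists of the integral over $t$ in \eqref{eq:L}. If $\Sigma$ has $d$ distinct eigenvalues, this correction has rank at most $d+1$. The kernels $L_a$ themselves have rank at most $M$, because $L_a(y,z)/h(z)$ is a polynomial in $1/z$ of degree at most $M$ without constant term.
\end{remark}

\begin{remark}
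Differentiation at $\tau=1$ gives $\tr L_0=\E\cN$ and $\tr(L_0-L_\infty)=\PP(\cN\text{ is odd})$. As a check, take $M=2$, $N=1$ and $u=\xi/(2\ell_1)$. The second trace then evaluates in Bessel functions to $ue^{-2u}\bigl(I_0(u)K_1(u)+I_1(u)K_0(u)\bigr)=e^{-2u}$, which is the correct $\chi^2_2$ tail.
\end{remark}

The same formula solves the two-sample problem. In particular it gives the exact power of Roy's largest root test for the equality of two covariance matrices, against every alternative.

\begin{cor}\label{cor:two}
Let $A_1,A_2$ be independent real $N\times N$ Wishart matrices with $M\ge2$ and $M_2\ge N$ degrees of freedom and covariances $\Sigma_1,\Sigma_2$. Let $\ell_j$ be the eigenvalues of $\Sigma_2^{-1}\Sigma_1$, and let $\cN$ be the number of eigenvalues of $A_2^{-1}A_1$ above $\xi>0$. Then \eqref{eq:main} holds, with the same contours and base point, for
\[
H(z)=z^{M-1}(1+\xi z)^{N-M-M_2}\prod_{j=1}^N\frac1{1-\ell_jz}.
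\]
\end{cor}

It also solves the GOE with an external source. Let $G$ be an $N\times N$ real symmetric matrix whose entries on and above the diagonal are independent centered Gaussians, with variance $2$ on the diagonal and $1$ off it.

\begin{prop}\label{prop:goe}
Let $a_1,\dots,a_N,x\in\R$, and let $\cN$ be the number of eigenvalues of $\operatorname{diag}(a_1,\dots,a_N)+G$ above $x$. Then \eqref{eq:main} holds for
\[
H(z)=e^{-z^2/2-xz}\prod_{j=1}^N\frac1{-a_j-z},\qquad o=-\infty.
\]
Here $q<\min(0,-a_1,\dots,-a_N)$ and $h(q)>0$. The path $\Gamma$ consists of the segments from $q$ to $e^{\pm i\pi/6}$, continued along the rays $\arg z=\pm\pi/6$, and $\cC$ is the line $\Re v=q-1$. Both are oriented upward.
\end{prop}

\subsection{Around the transition point; the real distributions}\label{sec:introlimit}

For $k\ge0$ and real $x,w_1,\dots,w_k$, take
\begin{equation}\label{eq:Hairy}
H(z)=e^{z^3/3-xz}\prod_{j=1}^k\frac1{w_j-z},\qquad
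V(t,v)=t+v+\sum_{j=1}^k\frac1{(w_j-t)(w_j-v)},\qquad o=-\infty.
\end{equation}
Fix $q<\min(0,w_1,\dots,w_k)-1$, and choose $h(q)>0$. Let $\Gamma$ consist of the segments from $q$ to $1\pm i$, continued along the rays $\arg z=\pm\pi/4$. Let $\cC$ consist of the segment of $\Re v=q-1$ between the rays $\arg v=\pm3\pi/4$, continued along these rays. Both are oriented upward. Again the determinants do not depend on $q$.

\begin{definition}\label{def:F}
With the data \eqref{eq:Hairy}, set
\[
F^{\R}_k(x;w_1,\dots,w_k)=\frac{\det(1-L_{-\infty})}{\sqrt{\det(1-L_\infty)}}.
\]
More generally, let $F^\R_{k,j}(x;w_1,\dots,w_k)$ be the sum of the first $j$ Taylor coefficients of $D_1(\tau)/\sqrt{D_2(\tau)}$ at $\tau=0$, so that $F^\R_{k,1}=F_k^\R$.
\end{definition}

The denominator is strictly positive; see Lemma \ref{lem:positive}.

\begin{theo}\label{thm:limit}
Fix $0\le k\le r$, and let $M/N=\gamma^2$ lie in a compact subset of $(0,\infty)$. Suppose that $\ell_{r+1}=\dots=\ell_N=1$, that $\ell_{k+1},\dots,\ell_r$ are bounded away from both ends of $(0,1+\gamma^{-1})$, and that
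\[
\ell_i=1+\gamma^{-1}-\frac{(1+\gamma)^{2/3}w_i}{\gamma M^{1/3}},\qquad 1\le i\le k.
\]
Then for each fixed $j$, uniformly for $x,w_1,\dots,w_k$ in compact sets,
\[
\PP\Bigl(\bigl(\lambda_j-(1+\gamma^{-1})^2\bigr)\frac{\gamma M^{2/3}}{(1+\gamma)^{4/3}}\le x\Bigr)
=F^\R_{k,j}(x;w_1,\dots,w_k)+O(M^{-1/3}).
\]
\end{theo}

The existence of the limit is due to \cite{BV2}. What is new is the formula and the rate. The theorem identifies $F^\R_{k,j}$ with the distributions of Bloemendal and Vir\'ag, and $F_0^\R$ with $F_{GOE}$.

The real law is obtained from the complex one by two determinants of size $k+2$. Write the function $V$ of \eqref{eq:Hairy} as $\sum_{i=1}^{k+2}P_i(t)Q_i(v)$, where the pairs $(P_i,Q_i)$ are $(t,1)$, $(1,v)$ and $((w_j-t)^{-1},(w_j-v)^{-1})$. Set
\[
s_a^{(i)}(y)=\frac12\int_a^yh(t)P_i(t)\,dt,\qquad
u^{(i)}(z)=\frac{h(z)}{2\pi i}\int_\cC\frac{Q_i(v)\,dv}{(z-v)H(v)},\qquad
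\langle s,u\rangle=\int_\Gamma s(z)u(z)\frac{dz}{2\pi i}.
\]

\begin{cor}\label{cor:finite}
Let $F_k(x;w)$ be the complex distribution of \cite{BBP}, where $w=(w_1,\dots,w_k)$. Then
\[
F_k^\R(x;w)=\sqrt{F_k(x;w)}\;
\frac{\det\bigl(\delta_{ij}+\langle(1-B)^{-1}s^{(i)}_{-\infty},u^{(j)}\rangle\bigr)_{1\le i,j\le k+2}}
{\sqrt{\det\bigl(\delta_{ij}+\langle(1-B)^{-1}s^{(i)}_{\infty},u^{(j)}\rangle\bigr)_{1\le i,j\le k+2}}}.
\]
\end{cor}

Our formulas involve one threshold at a time. We do not obtain the joint law of several eigenvalues, and we do not derive Painlev\'e representations.

\bigskip

The proof never integrates over $O(N)$. As in \cite{WKG1}, it works with the dual $M\times M$ matrix, whose characteristic function factors over eigenvalues. The functional equation of Sato and Shintani lets us count eigenvalues above a threshold, and the result is a Pfaffian of size $M$. The main point is that its matrix splits into a residue at the origin and an integral over $\Gamma$, and that the residue can be inverted in closed form for every $\Sigma$. This is similar in spirit to the Borodin--Okounkov formula for Toeplitz determinants \cite{BO}. The divided difference \eqref{eq:V} plays the same role as in Widom's comparison of orthogonal and unitary ensembles \cite{Widom}.

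Section \ref{sec:basic} contains the algebraic part. Theorem \ref{thm:main} and Corollary \ref{cor:two} are deduced in Section \ref{sec:exact}. Section \ref{sec:airy} contains the proofs of Theorem \ref{thm:limit} and Corollary \ref{cor:finite}, and Section \ref{sec:finite} that of Proposition \ref{prop:goe}.

\section{Basic formulas}\label{sec:basic}

We prove a statement in which the $\ell_j$ may have either sign.

\begin{prop}\label{prop:master}
Let $M\ge2$, let $g_1,\dots,g_N$ be independent standard Gaussian vectors in $\R^M$, and let $\ell_1,\dots,\ell_N$ be nonzero real numbers. Assume that $\eta>0$, or that $\eta=0$ and $N\ge M$. Let $\cN$ be the number of positive eigenvalues of
\[
Y=\frac12\Bigl(\sum_{j=1}^N\ell_jg_jg_j^T-\eta I_M\Bigr).
\]
Then \eqref{eq:main} holds for $H(z)=z^{M-1}e^{-\eta z}\prod_j(1-\ell_jz)^{-1}$ and $o=0$. The contours are as in \eqref{eq:H}, with the minimum of the $\pi_j$ taken over the positive ones.
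\end{prop}

The matrix $Y$ is almost surely invertible, since its determinant is a nonzero polynomial in the $g_j$. The functions $1/H(v)$ and $V(t,v)/H(v)$ have no pole in $v$ except at $0$, so $\cC$ may enclose negative $\pi_j$.

We use the following standard fact several times.

\begin{lemma}\label{lem:had}
Let $\rho$ be integrable on $\Gamma$. On the set of kernels with $|L(y,z)|\le\rho(z)$, the series \eqref{eq:series} converges absolutely and is continuous under pointwise convergence. If two such kernels differ by at most $\delta\rho(z)$, their determinants differ by at most $C\delta$, where $C$ depends only on $\int_\Gamma\rho\,|dz|$.
\end{lemma}

\begin{proof}
By Hadamard's inequality, the $n\times n$ determinant is at most $n^{n/2}\prod_i\rho(z_i)$. Changing one column at a time bounds the difference of two determinants by $n\delta$ times this quantity.
\end{proof}

Until Section \ref{sec:remove} we assume that \emph{$M$ is even and $\eta>0$}. We also fix $\epsilon>0$ and add to $Y$ an independent GOE matrix with characteristic function $e^{-\epsilon\tr T^2}$. Since $Y$ has all moments, the sum, again called $Y$, has a density in the Schwartz class. If the real symmetric matrix $T$ has eigenvalues $t_1,\dots,t_M$, then
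\begin{equation}\label{eq:char}
\E e^{i\tr TY}=\prod_{a=1}^M\psi(it_a),\qquad
\psi(z)=e^{\epsilon z^2-\eta z/2}\prod_{j=1}^N(1-\ell_jz)^{-1/2}.
\end{equation}
Set
\[
m=\frac{M-1}2,\qquad h(z)=z^m\psi(z),\qquad H=h^2,
\]
with principal branches throughout. Fix $0<q<\min_j|\pi_j|$, and let $\Gamma$ consist of the two rays from $q$ in the directions $e^{\pm i\pi/3}$.

\subsection{The Fourier transform of the signature}

Let $n_+(Y)$ be the number of positive eigenvalues of $Y$. Let $\mathcal O_{p,p'}$, $p+p'=M$, be the set of real symmetric matrices with $p$ positive and $p'$ negative eigenvalues. For a Schwartz function $\varrho$, put $\hat\varrho(T)=\int e^{i\tr TY}\varrho(Y)\,dY$.

We use the following theorem of Sato and Shintani \cite{SS} (see also \cite{Shintani,SF}). The integrals $\int_{\mathcal O_{p,p'}}|\det Y|^s\varrho(Y)\,dY$, which converge for $\Re s>0$, extend meromorphically to $s\in\mathbb C$. Each of them is a linear combination of the $M+1$ integrals $\int_{\mathcal O_{p,p'}}|\det T|^{-s-m-1}\hat\varrho(T)\,dT$, with meromorphic coefficients that do not depend on $\varrho$. The coefficients are also known \cite{Shintani,SF}. We derive them in the form that we need.

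\begin{lemma}\label{lem:fourier}
Let $\theta_l=\pi(l+s)/2$. As meromorphic functions of $s$,
\[
\int|\det Y|^s\tau^{n_+(Y)}\varrho(Y)\,dY
=C(s)\sum_{p+p'=M}u_{p,p'}\int_{\mathcal O_{p,p'}}|\det T|^{-s-m-1}\hat\varrho(T)\,dT,
\]
where $C(s)$ is a nonzero constant times $\prod_{j=1}^M\Gamma\bigl(s+\frac{j+1}2\bigr)$, and
\[
u_{p,p'}=\prod_{l=1}^p\bigl(\tau e^{-i\theta_l}+e^{i\theta_l}\bigr)\prod_{l=1}^{p'}\bigl(\tau e^{i\theta_l}+e^{-i\theta_l}\bigr).
\]
\end{lemma}

\begin{proof}
Let $T_j$ be the lower right $j\times j$ block of $T$, and $\Delta_j=\det T_j$, with $\Delta_0=1$. By the theorem just quoted, it suffices to treat $s>0$ and $\hat\varrho$ compactly supported in the set where all $\Delta_j\ne0$.

Almost every $Y$ can be written uniquely as $\sum_{j=1}^Md_jx_jx_j^T$, where $x_j=(0,\dots,0,1,x_j')$ and $x'_j\in\R^{j-1}$. In these coordinates,
\[
dY=\prod_j|d_j|^{j-1}\,dd_j\,dx_j',\qquad \det Y=\prod_jd_j,\qquad n_+(Y)=\#\{j:d_j>0\}.
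\]
Multiply $|\det Y|^s\tau^{n_+(Y)}$ by $\exp(-\delta\sum_j|d_j||x_j|^2)$. The integral of the product against $e^{-i\tr TY}$ converges absolutely and factors over $j$. Put $Z_j=\delta I+iT_j$. A Gaussian integral in $x_j'$ followed by a Gamma integral in $d_j$ shows that the half line $d_j>0$ contributes
\[
\tau\,\pi^{(j-1)/2}\,\Gamma\bigl(s+\tfrac{j+1}2\bigr)(\det Z_{j-1})^{-1/2}\Bigl(\frac{\det Z_j}{\det Z_{j-1}}\Bigr)^{-s-(j+1)/2}.
\]
The half line $d_j<0$ contributes the complex conjugate, without the factor $\tau$.

Now let $\delta\to0$. The limit is locally uniform where all $\Delta_j\neq0$. The moduli $|\Delta_{j-1}|^{-1/2}|\Delta_j/\Delta_{j-1}|^{-s-(j+1)/2}$ multiply to $|\det T|^{-s-m-1}$. Suppose that $T_{j-1}$ has signature $(l,l')$, so that $l+l'=j-1$. The phase of the displayed term is
\[
-\frac\pi4\bigl(l-l'\pm(2s+j+1)\bigr),
\]
where $\pm$ is the sign of $\Delta_j/\Delta_{j-1}$. This equals $-\theta_{l+1}$ if $T_j$ has signature $(l+1,l')$, and $\theta_{l'+1}$ if it has signature $(l,l'+1)$. The product over $j$ gives $u_{p,p'}$, and Fourier inversion completes the proof.
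\end{proof}

\subsection{A Pfaffian}

Let $\omega=e^{i\pi s}$, and set
\[
\alpha_p=\prod_{l=1}^p\bigl(\tau+(-1)^l\omega\bigr),\qquad
\beta_{p}=\prod_{l=1}^{p}\bigl(\tau+(-1)^l\omega^{-1}\bigr).
\]
Then $u_{p,p'}=\alpha_p\beta_{p'}e^{-i\pi(p-p')(s+m+1)/2}$. On $\mathcal O_{p,p'}$, the last factor turns $|\det T|^{-s-m-1}$ into $\prod_a(it_a)^{-s-m-1}$. Define the column vector
\begin{equation}\label{eq:f}
\ff(z)=z^{-s-m-1}\psi(z)\,(1,z,\dots,z^{M-1})^T=\sum_{n\ge-m}\ff_nz^{n-s-1}.
\end{equation}
Here $n$ runs over \emph{half-integers}, the vectors $\ff_n$ do not depend on $s$, and the series converges for $0<|z|<\min_j|\pi_j|$.

Apply Lemma \ref{lem:fourier} to the density of $Y$, and pass to the eigenvalues of $T$. The Jacobian is the Vandermonde determinant. By \eqref{eq:char}, the continuation of $\E[|\det Y|^s\tau^{\cN}]$ to sufficiently negative $\Re s$ equals a constant times
\begin{equation}\label{eq:ordered}
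C(s)\sum_{p+p'=M}\alpha_p\beta_{p'}\int\det\bigl(\ff(z_1),\dots,\ff(z_M)\bigr)\,dz_1\cdots dz_M.
\end{equation}
In this integral $z_1,\dots,z_M$ lie on the imaginary axis in upward order, the first $p'$ on $\gamma_-=(-i\infty,0)$ and the last $p$ on $\gamma_+=(0,i\infty)$.

We identify the exterior product $u\wedge v$ with the skew matrix $uv^T-vu^T$. The top degree coefficient of $e^A$ in the exterior algebra is then $\Pf A$. Write $z\prec z'$ for the order along a path, and let
\[
v_\pm=\int_{\gamma_\pm}\ff(z)\,dz,\qquad
\Omega_\pm=\iint_{z\prec z'\text{ in }\gamma_\pm}\ff(z)\wedge\ff(z')\,dz\,dz'.
\]
De Bruijn's formula \cite{dB} says that the ordered integral of $\ff(z_1)\wedge\dots\wedge\ff(z_p)$ over $\gamma_\pm$ is $\Omega_\pm^l/l!$ if $p=2l$, and $v_\pm\wedge\Omega_\pm^l/l!$ if $p=2l+1$. Moreover $\alpha_{2l}=\alpha_2^l$ and $\alpha_{2l+1}=\alpha_1\alpha_2^l$, and likewise for $\beta$. So the sum in \eqref{eq:ordered} is the top degree coefficient of
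\[
(1+\beta_1v_-)\,e^{\beta_2\Omega_-}\wedge(1+\alpha_1v_+)\,e^{\alpha_2\Omega_+}.
\]
Since $M$ is even, it equals $\Pf A(s)$, where
\begin{equation}\label{eq:As}
A(s)=\beta_2\Omega_-+\alpha_2\Omega_++\alpha_1\beta_1\,v_-\wedge v_+.
\end{equation}

We now continue $A(s)$ to $s=0$. Let $\FF$ be the primitive of $\ff$ which is given near $0$ by
\[
\FF(z)=\sum_{n\ge-m}\frac{\ff_nz^{n-s}}{n-s}.
\]
It equals $\int_0^z\ff$ when $\Re s$ is very negative. It is meromorphic in $s$, and it is regular at $s=0$ because $n$ is never $0$. Let $\FF_\pm$ be its limits at the upper and lower ends of $\Gamma$, and let $\Gamma_\pm$ be the two halves of $\Gamma$, oriented upward. The Gaussian factor in $\psi$ allows us to deform $\gamma_\pm$ into the union of $[0,q]$ and $\Gamma_\pm$. This gives
\[
v_\pm=\pm\FF_\pm,\qquad
\Omega_\pm=\pm I(s)+\int_{\Gamma_\pm}\FF\wedge d\FF,
\]
where
\[
I(s)=\int_0^q\FF\wedge d\FF=\sum_{n,n'\ge-m}\frac{\ff_n\wedge\ff_{n'}\;q^{n+n'-2s}}{(n-s)(n+n'-2s)}.
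\]
All these expressions are meromorphic in $s$. Only $I(s)$ is singular at $s=0$, where it has a simple pole coming from the terms $n'=-n$. Its coefficient in \eqref{eq:As} is $\alpha_2-\beta_2=-2i\sin2\pi s$. Therefore
\[
A(0)=A_0+(\tau^2-1)\int_\Gamma\FF\wedge d\FF-(\tau-1)^2\,\FF_-\wedge\FF_+,
\]
with
\begin{equation}\label{eq:A0}
A_0=2\pi i\sum_{|n|\le m}\frac{\ff_n\wedge\ff_{-n}}n=4\pi i\sum_{|n|\le m}\frac{\ff_n\ff_{-n}^T}n.
\end{equation}

From now on $s=0$. Put
\[
b=\int_\Gamma\ff(z)\,dz=\FF_+-\FF_-,\qquad
\Omega=\iint_{z\prec z'\text{ in }\Gamma}\ff(z)\wedge\ff(z')\,dz\,dz'.
\]
Then $\int_\Gamma\FF\wedge d\FF=\Omega+\FF_-\wedge\FF_+$ and $\FF_-\wedge\FF_+=\FF_+\wedge b$. The constant in front of the Pfaffian does not depend on $\tau$, and it is determined by taking $\tau=1$. We have proved that
\begin{equation}\label{eq:Pf1}
\E\,\tau^\cN=\frac{\Pf\bigl(A_0+(\tau^2-1)\Omega+2(\tau-1)\FF_+\wedge b\bigr)}{\Pf A_0}.
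\end{equation}

The Pfaffian $\Pf(A+c\,u\wedge b)$ is an affine function of $c$. So \eqref{eq:Pf1} writes $\E\tau^\cN$ as an even polynomial plus $\tau-1$ times an even polynomial. Such a decomposition is unique, and
\[
\tau^\cN=\tau^{2\lfloor\cN/2\rfloor}+(\tau-1)\,\tau^{2\lfloor\cN/2\rfloor}\mathbf 1_{\{\cN\text{ odd}\}}.
\]
Hence
\begin{equation}\label{eq:Pf2}
\E\,\tau^{2\lfloor\cN/2\rfloor}=\frac{\Pf\bigl(A_0+(\tau^2-1)\Omega\bigr)}{\Pf A_0}.
\end{equation}

\subsection{From the Pfaffian to the kernel}

For a skew matrix $A$ of even size and vectors $u,b$,
\begin{equation}\label{eq:rankone}
\det(A+ub^T)=\Pf A\cdot\Pf(A+u\wedge b).
\end{equation}
Indeed, when $A$ is invertible, both sides equal $(1+b^TA^{-1}u)\det A$.

Adopt the conventions $\FF(0)=0$ and $\FF(\infty)=\FF_+$, and define
\[
X_a=2\int_\Gamma\bigl(\FF(y)-\FF(a)\bigr)\ff(y)^T\,dy,\qquad a\in\{0,\infty\}.
\]
Since $\Omega=\int_\Gamma(2\FF-\FF_+-\FF_-)\ff^T\,dy$, we have
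\[
X_\infty=\Omega-bb^T,\qquad X_0-X_\infty=2\FF_+b^T.
\]
Apply \eqref{eq:rankone} with $A=A_0+(\tau^2-1)\Omega$, first for $u=-(\tau^2-1)b$ and then for $u=2(\tau-1)\FF_+-(\tau^2-1)b$. By \eqref{eq:Pf1} and \eqref{eq:Pf2},
\begin{align*}
\det\bigl(I+(\tau^2-1)A_0^{-1}X_\infty\bigr)&=\bigl(\E\tau^{2\lfloor\cN/2\rfloor}\bigr)^2,\\
\det\bigl(I+(\tau-1)A_0^{-1}(X_0+\tau X_\infty)\bigr)&=\E\tau^\cN\;\E\tau^{2\lfloor\cN/2\rfloor}.
\end{align*}
By the Cauchy--Binet formula, the left sides are the Fredholm determinants \eqref{eq:D} of the kernels
\begin{equation}\label{eq:Ltilde}
\widetilde L_a(y,z)=4\pi i\;\ff(z)^TA_0^{-1}\bigl(\FF(y)-\FF(a)\bigr).
\end{equation}
It remains to invert $A_0$.

\begin{lemma}\label{lem:invert}
$\widetilde L_a=L_a$ for $a\in\{0,\infty\}$.
\end{lemma}

\begin{proof}
For small $|v|$, expand
\[
\varphi_z(v):=\frac{h(z)}{(z-v)h(v)}=\sum_{n\le m}c_n(z)v^{-n},
\]
where $n$ again runs over half-integers. Every polynomial $P$ of degree less than $M$ satisfies
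\[
P(z)=\Res_{v=0}\frac{P(v)(z/v)^M}{z-v}.
\]
Apply this to $P(v)=(1,v,\dots,v^{M-1})^T$ and multiply by $z^{-m-1}\psi(z)$. Since $M=2m+1$, the result is
\begin{equation}\label{eq:reproduce}
\ff(z)=\Res_{v=0}\varphi_z(v)\ff(v)=\sum_{|n|\le m}c_n(z)\,\ff_n.
\end{equation}
The $M$ vectors $\ff_n$ with $|n|\le m$ form a triangular matrix with unit diagonal, because $\psi(0)=1$. In this basis $A_0$ is antidiagonal, by \eqref{eq:A0}. Hence
\[
\partial_y\widetilde L_a(y,z)=4\pi i\,\ff(z)^TA_0^{-1}\ff(y)=\sum_{|n|\le m}n\,c_n(y)c_{-n}(z).
\]
As $c_n=0$ for $n>m$, the sum may be extended over all $n$. It is therefore a single residue:
\[
\partial_y\widetilde L_a(y,z)=-\Res_{v=0}\;\varphi_z(v)\,\partial_v\varphi_y(v).
\]
Direct differentiation gives
\[
(\partial_y+\partial_v)\varphi_y(v)=\frac{h(y)}{2h(v)}V(y,v).
\]
Thus
\[
\partial_y\widetilde L_a(y,z)=\Res_{v=0}\biggl(\partial_y\frac{h(y)}{y-v}-\frac12h(y)V(y,v)\biggr)\frac{h(z)}{(z-v)H(v)}=\partial_yL_a(y,z).
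\]

We finally compare the constants of integration. For $a=\infty$, both kernels tend to $0$ as $y$ tends to the upper end of $\Gamma$. For $a=0$, continue both kernels in $y$ to small positive $y$, shrinking $\cC$ so that $y$ stays outside it. The integral from $0$ in \eqref{eq:L} converges, since $h(t)V(t,v)=O(t^{m-1})$ and $m>0$. Both kernels are then series in half-integer powers of $y$. Their difference is constant, so it is zero.
\end{proof}

This proves \eqref{eq:main} for even $M$, $\eta>0$ and $\epsilon>0$.

\subsection{Removing the restrictions}\label{sec:remove}

We take three limits. In each of them the kernels converge pointwise and are dominated by an integrable function of $z$, so that Lemma \ref{lem:had} applies. The law of $\cN$ converges in each case because the limiting matrix is almost surely invertible.

\emph{The limit $\epsilon\to0$.} The factor $e^{\epsilon z^2}$ is bounded on $\Gamma\cup[0,q]$, uniformly in $\epsilon\le1$, and it adds $4\epsilon$ to $V$. The factor $e^{-\eta z/2}$ gives exponential decay on $\Gamma$. This proves the proposition for even $M$ and $\eta>0$.

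\emph{Odd $M$.} Let $M\ge3$ be odd. Take the vectors $g_j$ in $\R^{M+1}$, and add one more term $\ell_0g_0g_0^T$ with $\ell_0=-1/\delta$. Let $\delta\downarrow0$. By the Schur complement formula, the number of positive eigenvalues tends almost surely to that of the compression of the other terms to $g_0^\perp$. This compression has the law of the $M\times M$ matrix $Y$.

The function $H$ of the larger model is $\delta\,H(z)\,z/(z+\delta)$, and its divided difference is
\[
V(t,v)-\frac1{tv}+\frac1{(t+\delta)(v+\delta)}.
\]
The constant factor $\delta$ cancels in \eqref{eq:L}. Keep $\Gamma$ and $\cC$ fixed. In the right half plane $|t+\delta|\ge|t|$, and $h(t)/t$ is integrable at $0$. So the kernels converge to those of $H$, with domination.

\emph{The case $\eta=0$.} If $N\ge M$, then $h(z)=O(|z|^{-1/2})$ on $\Gamma$, uniformly in $\eta\ge0$, and $V(t,v)=O(|t|^{-1})$. Hence $|L_a(y,z)|\le C|z|^{-3/2}$, and we may let $\eta\downarrow0$. This completes the proof of Proposition \ref{prop:master}. \qed

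\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:two}}\label{sec:exact}

Let $X$ be the $N\times M$ matrix with columns $\vec y_i$. After a rotation we may assume that $\Sigma$ is diagonal, so the $j$th row of $X$ is $\sqrt{\ell_j}\,g_j^T$. The nonzero eigenvalues of $MS=XX^T$ are those of $X^TX=\sum_j\ell_jg_jg_j^T$. Proposition \ref{prop:master} with $\eta=M\xi$ gives \eqref{eq:main}.

At $\tau=0$ the two expectations in \eqref{eq:main} are $\PP(\lambda_1\le\xi)$ and $\PP(\lambda_2\le\xi)$. Both are positive, so \eqref{eq:top} follows. Near $\tau=0$ we have $\E\tau^\cN=D_1(\tau)/\sqrt{D_2(\tau)}$, and $\PP(\lambda_j\le\xi)=\PP(\cN<j)$. Theorem \ref{thm:main} is proved.

For Corollary \ref{cor:two}, we may assume that $\Sigma_2=I$ and $A_1=XX^T$, with $X$ as above. Let $A_3$ be an independent $M\times M$ Wishart matrix with identity covariance and $M_2+M-N$ degrees of freedom. We claim that, given $X$, the nonzero eigenvalues of $A_2^{-1}XX^T$ and of $A_3^{-1}X^TX$ have the same law.

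By the singular value decomposition and rotation invariance, we may take $X$ diagonal. With $n=\min(M,N)$, the two sets of eigenvalues are then the same function of the upper left $n\times n$ blocks of $A_2^{-1}$ and $A_3^{-1}$. The inverse of either block is a Wishart matrix with identity covariance and $M_2-N+n$ degrees of freedom \cite[Section 3.2]{Muirhead}. This proves the claim.

So $\cN$ has the law of the number of positive eigenvalues of $X^TX-\xi A_3$. This matrix is of the form considered in Proposition \ref{prop:master}, with $\eta=0$. Its coefficients are $\ell_1,\dots,\ell_N$ together with $M_2+M-N$ copies of $-\xi$, and their total number is at least $M$. \qed

\section{Proofs of Theorem \ref{thm:limit} and Corollary \ref{cor:finite}}\label{sec:airy}

In this section $H,h,V,\Gamma,\cC$ denote the limiting data of Section \ref{sec:introlimit}. All constants are uniform over the parameter sets of Theorem \ref{thm:limit}, $q$ is chosen once for the whole compact set of $w$'s, and $M$ is large. As in \cite{BBP}, put
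\[
p_c=\frac\gamma{1+\gamma},\qquad \mu=p_c^{-2},\qquad \nu=\frac{(1+\gamma)^{4/3}}\gamma,\qquad
f(z)=-\mu z+\log z-\gamma^{-2}\log(1-z).
\]
Let $\sigma=\nu M^{1/3}$ and $\xi=\mu+\nu xM^{-2/3}$. For a complex number $z$, write $z'=p_c+z/\sigma$.

The determinants \eqref{eq:D} are unchanged by this affine change of variables, and by multiplication of $H$ by a positive constant. Thus the function \eqref{eq:H} may be replaced by
\begin{equation}\label{eq:HM}
H_M(z)=e^{M(f(z')-f(p_c))-xz}\,\frac{g(z')}{g(p_c)}\prod_{j=1}^k\frac1{w_{j,M}-z},\qquad
g(z)=\frac{(1-z)^r}{z\prod_{j=k+1}^r(\pi_j-z)},
\end{equation}
where $w_{j,M}=\sigma(\pi_j-p_c)=w_j+O(\sigma^{-1})$. Let $h_M$ and $V_M$ be the corresponding root and divided difference. The base point becomes $-\sigma p_c$, and we set $h_MV_M=0$ on the real axis to its left. The path $\Gamma$ is admissible for $H_M$. The circle around $-\sigma p_c$ can be opened into $\cC$, because $1/H_M$ decays exponentially in the left sector.

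\subsection{Estimates along the contours}

A direct computation gives
\[
f'(z)=\frac{(z-p_c)^2}{p_c^2}\Bigl(\frac1z+\frac1{1-z}\Bigr),\qquad f'''(p_c)=2\nu^3.
\]
If $z=p_c+te^{i\theta}$ and $\cos2\theta=0$, it follows that
\[
\frac d{dt}\Re f(z)=\frac{t^2\cos3\theta}{p_c^2}\Bigl(\frac{p_c}{|z|^2}+\frac{1-p_c}{|1-z|^2}\Bigr).
\]
This is negative for $\theta=\pm\pi/4$ and positive for $\theta=\pm3\pi/4$. Its absolute value is at least $ct^2/(1+t)^2$. Also $f'(z)\ge c(z-p_c)^2$ on $(0,p_c)$. Integrating, we obtain
\begin{equation}\label{eq:descent}
M\,\Re\bigl(f(z')-f(p_c)\bigr)\le-c\min(|z|^3,\sigma^2|z|)
\end{equation}
on the two rays of $\Gamma$ and on $(-\sigma p_c,0)$. On the two rays of $\cC$, the same bound holds for the negative of the left side.

\begin{lemma}\label{lem:est}
For $z\in\Gamma$, $v\in\cC$ and $t\in\Gamma\cup(-\infty,q]$,
\begin{gather*}
|h_M(z)-h(z)|\le C\sigma^{-1}e^{-|z|},\qquad
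\bigl|H_M(v)^{-1}-H(v)^{-1}\bigr|\le C\sigma^{-1}e^{-|v|},\\
|h_M(t)V_M(t,v)-h(t)V(t,v)|\le C\sigma^{-1}e^{-|t|}(1+|v|)^2.
\end{gather*}
\end{lemma}

\begin{proof}
On $\Gamma\cup\cC$ the point $z'$ stays away from $0$, $1$ and $\pi_{k+1},\dots,\pi_r$. So $g(z')^{\pm1}$ is bounded there by a fixed power of $1+|z|$. From \eqref{eq:V} and \eqref{eq:HM},
\begin{align*}
V_M(t,v)={}&\Bigl(t+v+\frac{1-\gamma^2}{\gamma\sigma}tv\Bigr)\frac{p_c^2(1-p_c)^2}{t'v'(1-t')(1-v')}\\
&+\sum_{j=1}^k\frac1{(w_{j,M}-t)(w_{j,M}-v)}+O\bigl(\sigma^{-2}(1+|t'|^{-1})\bigr).
\end{align*}

First consider points of the contours with modulus at most $\sigma^{1/4}$. Taylor's formula gives
\[
H_M(z)=H(z)\bigl(1+O(\sigma^{-1}(1+|z|^4))\bigr).
\]
For such $t$ and all $v\in\cC$, we also have $V_M(t,v)-V(t,v)=O(\sigma^{-1}(1+|t|+|v|)^2)$. The function $h$ on $\Gamma\cup(-\infty,q]$ and the function $1/H$ on $\cC$ are $O(e^{-c|z|^3})$. The three bounds follow in this range.

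For points of modulus larger than $\sigma^{1/4}$, each of the two terms in each difference satisfies the bound by itself, by \eqref{eq:descent}. The only factors that are not polynomially bounded are $e^{\pm xz}$, which \eqref{eq:descent} dominates, and the negative powers of $t'$ on the real segment. The latter contribute at most $C(t')^{-3}$ to $|h_MV_M|^2$. For $0<t'\le p_c$ and $M\ge6$,
\[
e^{\frac M2(f(t')-f(p_c))}\le e^{3(f(t')-f(p_c))}\le C(t')^3,
\]
so these powers are absorbed at the cost of halving $c$ in \eqref{eq:descent}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}

The distance between $\Gamma$ and $\cC$ is at least $1$. By Lemma \ref{lem:est}, the kernels of $H_M$ and of $H$ are bounded by $Ce^{-|z|}$ and differ by at most $C\sigma^{-1}e^{-|z|}$. Lemma \ref{lem:had} gives
\begin{equation}\label{eq:Dconv}
D_i^{(M)}(\tau)=D_i(\tau)+O(M^{-1/3}),\qquad i=1,2,\quad|\tau|\le1,
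\end{equation}
where $D_i^{(M)}$ are the determinants of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:positive}
For the data \eqref{eq:Hairy}, $\det(1-L_\infty)>0$ for all real $x,w_1,\dots,w_k$.
\end{lemma}

\begin{proof}
By \eqref{eq:top} and \eqref{eq:Dconv}, this function of $x$ is a limit of squares of distribution functions. So it is nonnegative and nondecreasing. It extends to an entire function of $x$, because its series converges locally uniformly in complex $x$. We have $\Re z\ge q$ on $\Gamma$ and $\Re v\le q-1$ on $\cC$. Hence $|L_\infty(y,z)|\le Ce^{-x}e^{-|z|}$ for $x\ge0$, and the determinant tends to $1$ as $x\to+\infty$. If it vanished at a real point, it would vanish on a half line and therefore identically.
\end{proof}

By continuity and compactness, there is $\delta>0$ such that $\Re D_2(\tau)\ge\delta$ for $|\tau|\le\delta$, over the whole parameter set. On this disk, \eqref{eq:main} and \eqref{eq:Dconv} give
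\[
\E\tau^\cN=\frac{D_1(\tau)}{\sqrt{D_2(\tau)}}+O(M^{-1/3}).
\]
Cauchy's estimates transfer the bound to the first $j$ Taylor coefficients. \qed

\subsection{Proof of Corollary \ref{cor:finite}}\label{sec:finiterank}

Take $M\ge N$. Proposition 2.1 of \cite{BBP} expresses the complex distribution function as the determinant of an operator on $L^2((\xi,\infty))$. This operator factors through $L^2(\Gamma)$. Reverse the order of the two factors and use
\[
M\int_\xi^\infty e^{M\zeta(v-z)}\,d\zeta=\frac{e^{M\xi(v-z)}}{z-v}.
\]
The result is $\det(1-B)$ for the function \eqref{eq:H} with $z^M$ in place of $z^{M-1}$. This replacement only changes $g$ in \eqref{eq:HM}, so Lemma \ref{lem:est} still holds. Comparing with Theorem 1.2 of \cite{BBP}, which states that the complex distribution function converges to $F_k(x;w)$, we find that
\[
\det(1-B)=F_k(x;w)
\]
for the data \eqref{eq:Hairy}. The proof of Lemma \ref{lem:positive} shows that this number is positive.

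On $L^2(\Gamma,e^{-|z|}|dz|)$ the operator $B$ is an integral over $\cC$ of rank one operators with integrable norms. It is thus of trace class, and $1-B$ is invertible. Finally,
\[
L_a(y,z)=B(y,z)-\sum_{i=1}^{k+2}s_a^{(i)}(y)\,u^{(i)}(z).
\]
The formula for the determinant of a finite rank perturbation, applied to both determinants in Definition \ref{def:F}, gives the corollary. \qed

\section{Samples of finitely many variables}\label{sec:finite}

We now prove Proposition \ref{prop:goe}. Fix $N$ and let $M\to\infty$, with $\Sigma$ diagonal and
\[
\pi_j=1-\frac{a_j}{\sqrt M},\qquad\xi=1+\frac x{\sqrt M}.
\]
By the central limit theorem, $\sqrt M(S-I)$ converges in law to $\operatorname{diag}(a_1,\dots,a_N)+G$. Almost surely $x$ is not an eigenvalue of the limit, so the right sides of \eqref{eq:main} converge.

For the left sides, write $z'=1+z/\sqrt M$. In the variable $z$, and up to a positive constant, the function \eqref{eq:H} and its divided difference become
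\[
H_M(z)=(z')^{M-1}e^{-\sqrt Mz-xz}\prod_{j=1}^N\frac1{-a_j-z},\qquad
V_M(t,v)=-\frac{1-M^{-1}}{t'v'}+\sum_{j=1}^N\frac1{(a_j+t)(a_j+v)}.
\]
They converge pointwise to the data of the proposition. For $M>N+1$, the circle around the base point $-\sqrt M$ can be opened into the line $\cC$. It remains to check domination for large $M$.

Along $\zeta=1+te^{i\theta}$,
\[
\frac d{dt}\Re(\log\zeta-\zeta)=-\frac{t(\cos2\theta+t\cos\theta)}{|\zeta|^2}.
\]
For $\theta=\pm\pi/6$ this is at most $-ct/(1+t)$. Hence $|h_M(z)|\le Ce^{-|z|}$ on $\Gamma$, and $V_M$ is bounded on $\Gamma\times\cC$.

For $-\sqrt M<t\le q$ we have $t'e^{1-t'}\le e^{-t^2/(2M)}$. Therefore
\[
|h_M(t)V_M(t,v)|^2\le C\bigl(t'e^{1-t'}\bigr)^{M-3}e^{C|t|}\le Ce^{-2|t|}.
\]
Finally, on $\cC$,
\[
|H_M(v)|^{-1}\le C(1+|v|)^N\Bigl(1+\frac{(\Im v)^2}M\Bigr)^{-(M-1)/2}\le C(1+|v|)^{-2}.
\]
So the kernels converge pointwise and are bounded by $Ce^{-|z|}$. Lemma \ref{lem:had} completes the proof. \qed

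\end{document}
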